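\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bG}{\mathbf{G}}

\begin{document}
\title[Simple zeros of zeta-functions of quartic fields]{Common zeros of Dirichlet $L$-functions and simple zeros of zeta-functions of quartic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11M26, 11M06, 11R42}
\keywords{simple zeros; common zeros; Dirichlet $L$-function; Dedekind zeta-function.}

\begin{abstract}
We study the zeros shared by Dirichlet $L$-functions whose characters satisfy multiplicative relations. We prove that for almost all Galois quartic fields, ordered by discriminant, the Dedekind zeta-function has at least $cT\log T$ simple zeros on the critical line up to height $T$, for arbitrarily large $T$. Here $c>0$ is absolute. We also obtain this order of magnitude for $\zeta(s)\prod_iL(s,\chi_i)\prod_{i<j}L(s,\chi_i\chi_j)$, for almost all choices of any fixed number of characters. The results are unconditional.
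\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be an abelian number field of discriminant $d_K$, and write $s=\sigma+it$. The Dedekind zeta-function of $K$ factors as
\[
 \zeta_K(s)=\prod_{\chi}L(s,\chi),
\]
where $\chi$ runs over a group of $[K:\mathbb Q]$ Dirichlet characters. All characters in this paper are primitive, and $\chi\psi$ denotes the primitive character inducing the product. The number of zeros $\rho=\beta+i\gamma$ of $\zeta_K(s)$ with $0<\gamma\le T$ is asymptotic to $[K:\mathbb Q]\frac{T}{2\pi}\log T$.

For a product $Z(s)$ of Dirichlet $L$-functions we put
\[
 N_s(T,Z)=|\{0<\gamma\le T:\ Z(\tfrac12+i\gamma)=0,\ Z'(\tfrac12+i\gamma)\ne0\}|.
\]
One expects that the non-trivial zeros of each $L(s,\chi)$ are simple, and that two different $L(s,\chi)$ never share a non-trivial zero. Together these statements say that $\zeta_K(s)$ has only simple non-trivial zeros for every abelian $K$.

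Much is known about the first statement. Heath-Brown \cite{HB} and Selberg showed by Levinson's method that a third of the zeros of $\zeta(s)$ are simple and on the critical line. In 2026 Alp\"oge and Furman \cite{AF} obtained more than two thirds, for any fixed $L(s,\chi)$ (see also Lamzouri \cite{Lam}). Under the Riemann Hypothesis, Xu \cite{Xu} obtained $71.27\%$ for $\zeta(s)$. On average over characters and moduli, Wu \cite{Wu} proved that more than $60.26\%$ of the zeros are simple, and Chandee, Lee, Liu and Radziwi\l\l\ \cite{CLLR} obtained $11/12$ under the Generalized Riemann Hypothesis. In these averages a zero shared by two $L$-functions is counted as two unrelated zeros, as Wu points out. A proof of the Generalized Riemann Hypothesis for Dirichlet $L$-functions has recently been announced (see \cite{Liu}). We do not use it.

Far less is known about the second statement. Fujii \cite{FujV} and Bombieri and Perelli \cite{BP} counted the points at which two $L$-functions vanish to different orders, and Banks \cite{Ban} studied the non-vanishing of linear combinations of Dirichlet $L$-functions at the zeros of an automorphic $L$-function. A simple zero of $\zeta_K(s)$, however, is a point at which all the factors but one are non-zero at the same time. For quadratic $K$, Conrey, Ghosh and Gonek \cite{CGG1} found $\gg T^{6/11}$ simple zeros in 1986, and a positive proportion under the Riemann Hypothesis \cite{CGG2}. Wu and Zhao \cite{WZ} raised the unconditional exponent to $6/7-\epsilon$. We know of no published result giving infinitely many simple zeros for a field of degree four or more, even under the Generalized Riemann Hypothesis.

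In this work we treat degree four. By Baily \cite{Bai}, there are $\asymp X^{1/2}(\log X)^2$ biquadratic fields and $O(X^{1/2})$ cyclic quartic fields with $|d_K|\le X$. So the following theorem covers almost all Galois quartic fields.

\begin{theorem}\label{thm1}
There is an absolute constant $c>0$ with the following property. If $X\ge1$ and $T$ is sufficiently large in terms of $X$, then
\begin{equation}\label{1.1}
 N_s(T,\zeta_K)\ge cT\log T
\end{equation}
for all but $O(X^{1/2})$ of the Galois quartic fields $K$ with $|d_K|\le X$. Consequently all but $O(X^{1/2})$ of these fields satisfy
\begin{equation}\label{1.2}
 \limsup_{T\to\infty}\frac{N_s(T,\zeta_K)}{T\log T}\ge c .
\end{equation}
\end{theorem}

The method also applies to products of arbitrarily large degree.

\begin{theorem}\label{thm2}
For each $k\ge2$ there is a constant $c_k>0$ with the following property. Let $\mathcal A_1,\dots,\mathcal A_k$ be finite sets of characters, each having at least $n$ elements, and let $T$ be sufficiently large in terms of these sets. Then
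\[
 Z(s)=\zeta(s)\prod_{i\le k}L(s,\chi_i)\prod_{i<j\le k}L(s,\chi_i\chi_j)
\]
satisfies $N_s(T,Z)\ge c_kT\log T$ for all but a proportion $O_k(n^{-1/3})$ of the tuples $(\chi_1,\dots,\chi_k)\in\mathcal A_1\times\dots\times\mathcal A_k$.
\end{theorem}

Both theorems follow from a non-vanishing result for arbitrary sets of points. Put $\cL=\log T$. We call $\Gamma\subset[T,2T]$ \emph{well-spaced} if any two of its points differ by at least $1/\cL$. We call a finite array of characters $(\chi_{ab})_{a\in A,\,b\in B}$ \emph{Latin} if no character occurs twice in one row or twice in one column.

\begin{theorem}\label{thm3}
For each $\delta>0$ there is a constant $c(\delta)>0$ with the following property. Let $(\chi_{ab})_{a\in A,\,b\in B}$ be a Latin array, and let $T$ be sufficiently large in terms of $\delta$ and the array. Let $\Gamma\subset[T,2T]$ be well-spaced, and let $\Gamma_a$ $(a\in A)$ and $\Gamma_b'$ $(b\in B)$ be any subsets of $\Gamma$. Then the number of pairs $(a,b)$ for which $|\Gamma_a\cap\Gamma'_b|\ge\delta T\cL$ but
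\[
 |\{t\in\Gamma_a\cap\Gamma'_b:\ L(\tfrac12+it,\chi_{ab})\ne0\}|<c(\delta)T\cL
\]
is $O_\delta\big(|A|^{2/3}|B|+|A||B|^{2/3}\big)$.
\end{theorem}

These results fall short of the conjecture in several ways. The constants are small, and the exceptional fields are not identified. For a fixed field we reach the true order $T\log T$ only along a sequence of heights. We do not improve the proportion of simple zeros of a single $L(s,\chi)$.

\section{Sketch of the proof}
For a biquadratic field we have
\[
 \zeta_K(s)=\zeta(s)L(s,\chi)L(s,\psi)L(s,\chi\psi).
\]
We start from $\gg T\cL$ well-spaced simple zeros of $\zeta(s)$, and remove the zeros of the other factors one factor at a time. The difficulty is the last factor. When we reach it, the remaining points depend on both $\chi$ and $\psi$, so there is no free character to average over.

What we can use is that the remaining set has the form $\Gamma_\chi\cap\Gamma'_\psi$. At each point $t$, a sum over the pairs $(\chi,\psi)$ with $t\in\Gamma_\chi\cap\Gamma'_\psi$ is a bilinear form. It is therefore bounded by a matrix norm, and that norm is bounded by a fourth moment. This is the four-cycle argument from the theory of quasi-random graphs \cite{CGW}, or the case of complexity one in the language of Green and Tao \cite{GT}.

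Fourth moments are elementary for Dirichlet polynomials of length below $T^{1/2}$. If $M(s,\chi)$ is a mollifier of length $T^\theta$, the functional equation gives
\begin{equation}\label{2.1}
 L(\tfrac12+it,\chi)M(\tfrac12+it,\chi)=1+G_\chi(t)+E_\chi(t).
\end{equation}
Here $G_\chi$ consists of polynomials that are short enough, and $E_\chi$ collects the terms $n^{-s}$ with $n=T^{1/2+O(\theta)}$. The mean square of $E_\chi$ is bounded, but it does not tend to zero with $\theta$.

To make it small we take for $M$ the average of $J$ mollifiers, whose exponents $\theta$ decrease geometrically. This resembles the logarithmic cut-off used to show that a point of the plane has capacity zero. The $J$ error terms are almost orthogonal, so their average has mean square $O(1/J)$. The term $G_\chi$ becomes larger, but only by a factor depending on $J$, and the matrix norm recovers this loss.

We prove the fourth moment estimate in section \ref{sec3} and the decomposition \eqref{2.1} in section \ref{sec4}. Theorem \ref{thm3} is proved in section \ref{sec5}, and Theorems \ref{thm1} and \ref{thm2} in section \ref{sec6}.

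\section{A fourth moment result}\label{sec3}
Write $u_n=\log n/\cL$. We call a smooth compactly supported function $w$ on $\mathbb R^2$ \emph{admissible} if, for some $\eta>0$, it vanishes at all $(u,v)$ with $u,v\ge0$ and $u+v>1/2-\eta$. For such $w$ and a character $\chi$ of conductor $q$, put
\begin{align*}
 U_\chi(t;w)&=\sum_{d,m\ge1}\frac{\mu(d)\chi(dm)}{(dm)^{1/2+it}}\,w(u_d,u_m)-w(0,0),\\
 D_\chi(t;w)&=q^{-it}\sum_{d,m\ge1}\frac{\mu(d)\chi(d)\bar\chi(m)}{d^{1/2+it}m^{1/2-it}}\,w(u_d,u_m).
\end{align*}
Fix a smooth compactly supported function $\Phi\ge0$ which equals $1$ on $[1,3]$.

\begin{lemma}\label{lem1}
Let $w$ be admissible, and let $H_\chi(t)$ denote either $U_\chi(t;w)$ or $D_\chi(t;w)$. For fixed characters $\chi_1,\dots,\chi_4$ put
\[
 I(T)=\frac1T\int\Phi\Big(\frac tT\Big)H_{\chi_1}(t)\overline{H_{\chi_2}(t)}H_{\chi_3}(t)\overline{H_{\chi_4}(t)}\,dt .
\]
Then $\limsup_{T\to\infty}|I(T)|\le C(w)$, where $C(w)$ does not depend on the characters. If the four characters are distinct, then $I(T)\to0$.
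\end{lemma}

\begin{proof}
The product of the four sums is a combination of terms $(h/k)^{it}$ with $hk\ll T^{2-4\eta}$. If $h\ne k$, then $|\log(h/k)|\gg(hk)^{-1/2}\gg T^{-1+2\eta}$, so these terms contribute $o(1)$ by the decay of $\widehat\Phi$. Let $f$ be a random completely multiplicative function, with the $f(p)$ independent and uniform on the unit circle. Let $H_\chi(f)$ be the result of replacing each $n^{-it}$ by $f(n)$, and each $n^{it}$ by $\bar f(n)$, in $H_\chi(t)$. The terms with $h=k$ give
\begin{equation}\label{3.1}
 I(T)=\widehat\Phi(0)\,\bE\big[H_{\chi_1}(f)\overline{H_{\chi_2}(f)}H_{\chi_3}(f)\overline{H_{\chi_4}(f)}\big]+o(1).
\end{equation}

We separate the variables as is usual for smooth sieve weights (compare \cite{GT}). Write
\[
 w(u,v)=\iint\widehat w(\xi,\xi')e^{-i\xi u-i\xi'v}\,d\xi\,d\xi'
\]
with $\widehat w$ a Schwartz function. Then
\[
 U_\chi(f)=\iint\widehat w\,(R_\chi-1)\,d\xi\,d\xi',\qquad D_\chi(f)=f(q)\iint\widehat w\,R^*_\chi\,d\xi\,d\xi',
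\]
where
\begin{align*}
 R_\chi(\xi,\xi')&=\prod_{p\le T}\frac{1-\chi(p)f(p)p^{-1/2}e^{-i\xi u_p}}{1-\chi(p)f(p)p^{-1/2}e^{-i\xi'u_p}},\\
 R^*_\chi(\xi,\xi')&=\prod_{p\le T}\frac{1-\chi(p)f(p)p^{-1/2}e^{-i\xi u_p}}{1-\bar\chi(p)\bar f(p)p^{-1/2}e^{-i\xi'u_p}}.
\end{align*}

Consider a product of at most four of these expressions or their conjugates. Its factor at $p$ is a power series $1+\alpha_pf(p)p^{-1/2}+\cdots$ in $f(p)p^{-1/2}$, times a power series $1+\beta_p\bar f(p)p^{-1/2}+\cdots$ in $\bar f(p)p^{-1/2}$. The $r$-th coefficients of both series are $O((r+1)^8)$. So the mean of this factor is
\begin{equation}\label{3.2}
 1+\frac{\alpha_p\beta_p}{p}+O\Big(\frac1{p^2}\Big),
\end{equation}
with an absolute implied constant.

For $|R_\chi|^4$ we have $0\le\alpha_p\beta_p\le4\min(4,|\xi-\xi'|^2u_p^2)$. By Mertens' estimates,
\begin{equation}\label{3.3}
 \bE|R_\chi(\xi,\xi')|^4\ll(2+|\xi|+|\xi'|)^{O(1)}
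\end{equation}
uniformly in $\chi$ and $T$. The same bound holds for $R_\chi^*$, because $|R^*_\chi(\xi,\xi')|=|R_\chi(\xi,-\xi')|$. Minkowski's inequality now gives $\bE|H_\chi(f)|^4\ll_w1$. The first assertion follows from \eqref{3.1} and H\"older's inequality.

Now suppose that the characters are distinct. By \eqref{3.3} and dominated convergence, we may fix the eight variables $\xi_j,\xi_j'$ and show that the expectation of the integrand tends to $0$. From here on the implied constants may depend on these variables and on the characters.

For $H=D$, the primes dividing the conductors contribute a bounded factor. At the other primes
\[
 \alpha_p\beta_p=-|\chi_1(p)-\chi_2(p)+\chi_3(p)-\chi_4(p)|^2+O(u_p).
\]
The series $\sum_p\chi_j(p)\bar\chi_l(p)/p$ converges for $j\ne l$. Hence the sum of $\alpha_p\beta_p/p$ is $-4\log\cL+O(1)$, and the expectation is $O(\cL^{-4})$.

For $H=U$, we multiply out the four factors $R_{\chi_j}-1$, the second and fourth being conjugated. It suffices to show that each of the sixteen resulting products has mean tending to $1$. For such a product
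\[
 \alpha_p=\sum_j\chi_j(p)g_j(u_p),\qquad\beta_p=\sum_l\overline{\chi_l(p)g_l(u_p)},
\]
where $g_j(u)=e^{-i\xi_j'u}-e^{-i\xi_ju}$, and $j$ and $l$ run over subsets of $\{1,3\}$ and $\{2,4\}$ respectively. For each fixed $p$, the local factor tends to $1$ and $\alpha_p\beta_p$ tends to $0$. By \eqref{3.2} and dominated convergence, the mean is therefore $\exp(\sum_{p\le T}\alpha_p\beta_p/p+o(1))$. Put $g=g_j\bar g_l$. Since $g(0)=0$,
\[
 \sum_{p\le T}\frac{\chi_j(p)\bar\chi_l(p)}{p}g(u_p)=\int_0^1g'(x)\sum_{T^x<p\le T}\frac{\chi_j(p)\bar\chi_l(p)}{p}\,dx .
\]
The inner sum is bounded, and tends to $0$ for each $x>0$. So the integral tends to $0$, which completes the proof.
\end{proof}

For a matrix $\bH$ let $\|\bH\|_4=(\operatorname{tr}(\bH\bH^*)^2)^{1/4}$. This is a norm, and it is at least the operator norm.

\begin{lemma}\label{lem2}
Let $H_\chi$ be as in Lemma \ref{lem1}, let $(\chi_{ab})_{a\in A,\,b\in B}$ be a Latin array, and let $T$ be sufficiently large in terms of $w$ and the array. Let $s_{ab}$ be complex numbers with $|s_{ab}|\le1$ which vanish outside a set $\cB\subset A\times B$. Put $\bH(t)=(s_{ab}H_{\chi_{ab}}(t))$. Then, for every well-spaced $\Gamma\subset[T,2T]$,
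\[
 \sum_{t\in\Gamma}\|\bH(t)\|_4^4\ll_w T\cL\,|\cB|\,(|A|+|B|).
\]
\end{lemma}

\begin{proof}
We may assume that $\cB$ is not empty. We have
\[
 \|\bH\|_4^4=\sum_{a,a',b,b'}\bH_{ab}\overline{\bH_{a'b}}\bH_{a'b'}\overline{\bH_{ab'}}.
\]
Fix $(a,b)\in\cB$. The four characters are distinct unless $a'=a$, or $b'=b$, or $\chi_{a'b'}=\chi_{ab}$, or $\chi_{ab'}=\chi_{a'b}$. In each of the last three cases $a'$ determines $b'$. So at most $3|A|+|B|$ pairs $(a',b')$ are of this kind, and Lemma \ref{lem1} gives
\begin{equation}\label{3.4}
 \int_T^{3T}\|\bH(t)\|_4^4\,dt\ll_wT|\cB|(|A|+|B|)
\end{equation}
for large $T$, uniformly in the $s_{ab}$. Next,
\begin{align*}
 U'_\chi(t;w)&=-i\cL\,U_\chi(t;(u+v)w),\\
 D'_\chi(t;w)&=-i\cL\,D_\chi(t;(u-v)w)-i(\log q)D_\chi(t;w).
\end{align*}
The weights $(u\pm v)w$ are admissible, and $\log q\le\cL$ for large $T$. Hence \eqref{3.4} also holds with $\cL^{-1}\bH'$ in place of $\bH$. Finally, for $t_0\in\Gamma$,
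\[
 \|\bH(t_0)\|_4\le\cL\int_{t_0}^{t_0+1/\cL}\big(\|\bH(t)\|_4+\|\cL^{-1}\bH'(t)\|_4\big)\,dt .
\]
We take fourth powers, apply H\"older's inequality, and sum over $t_0$. The intervals do not overlap, so the lemma follows.
\end{proof}

\section{Decomposition of the mollified $L$-function}\label{sec4}
Fix a smooth function $P:\mathbb R\to[0,1]$, supported in $[-1,1]$, with $P(0)=1$. For $0<\theta\le1/64$ put
\[
 \lambda_d=\mu(d)P(u_d/\theta),\qquad M_\theta(s,\chi)=\sum_d\frac{\lambda_d\chi(d)}{d^s},\qquad b_\theta(n)=\sum_{d\mid n}\lambda_d .
\]
We first recall Selberg's sieve bound in the form we need.

\begin{lemma}\label{lem3}
Let $I\subset[1/4,3/4]$ be an interval of length $\ell>0$. If $T$ is sufficiently large in terms of $\theta$ and $\ell$, then
\[
 \sum_{u_n\in I}\frac{b_\theta(n)^2}{n}\ll\frac{\ell}{\theta},
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
We have $\sum_{n\le x}b_\theta(n)^2=x\mathfrak S+O(T^{2\theta})$, where $\mathfrak S=\sum_{d,e}\lambda_d\lambda_e/[d,e]$. By partial summation it suffices to show that $\mathfrak S\ll1/(\theta\cL)$. Write $P(u)=\int g(\xi)e^{-(1+i\xi)u}d\xi$ with $g$ a Schwartz function. With $z=(1+i\xi)/(\theta\cL)$ and $z'=(1+i\xi')/(\theta\cL)$,
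\[
 \mathfrak S=\iint g(\xi)g(\xi')\prod_p\Big(1-\frac1{p^{1+z}}-\frac1{p^{1+z'}}+\frac1{p^{1+z+z'}}\Big)d\xi\,d\xi' .
\]
The product is $\ll\theta\cL/|\zeta(1+z)\zeta(1+z')|$. Also $1/\zeta(1+z)\ll|z|$ for $|z|\le1$, and $1/\zeta(1+z)\ll\theta\cL$ for $|z|>1$. In both cases $1/\zeta(1+z)\ll(1+\xi^2)/(\theta\cL)$, and the bound for $\mathfrak S$ follows.
\end{proof}

Let $J\ge1$ and $\theta_j=4^{-j-2}$, and define
\[
 F_\chi(t)=L(\tfrac12+it,\chi)\cdot\frac1J\sum_{j=1}^JM_{\theta_j}(\tfrac12+it,\chi).
\]
We also put $\vartheta(t)=-t\log(t/2\pi e)$.

\begin{lemma}\label{lem4}
There are admissible functions $w_j,w_j^*$, depending only on $j$, and numbers $\epsilon_\chi$ of modulus $1$, with the following property. Put
\[
 G_\chi(t)=\frac1J\sum_{j=1}^J\Big(U_\chi(t;w_j)+\epsilon_\chi e^{i\vartheta(t)}D_\chi(t;w_j^*)\Big)
\]
and $E_\chi=F_\chi-1-G_\chi$. If $T$ is sufficiently large in terms of $\chi$ and $J$, then
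\begin{equation}\label{4.1}
 \sum_{t\in\Gamma}|E_\chi(t)|^2\ll\frac{T\cL}{J},\qquad\sum_{t\in\Gamma}|F_\chi(t)|^2\ll_JT\cL
\end{equation}
for every well-spaced $\Gamma\subset[T,2T]$. The first implied constant is absolute, and the second depends only on $J$.
\end{lemma}

\begin{proof}
We first treat a single exponent $\theta=\theta_j$. Choose smooth functions $\omega^-,\omega^+:\mathbb R\to[0,1]$ with
\begin{align*}
 \omega^-(x)&=1\quad(x\le\tfrac12-2\theta),&\omega^-(x)&=0\quad(x\ge\tfrac12-\theta),\\
 \omega^+(x)&=1\quad(x\le\tfrac12+3\theta),&\omega^+(x)&=0\quad(x\ge\tfrac12+4\theta).
\end{align*}
The function $\Omega(z)=-\int(\omega^+)'(x)T^{xz}dx$ is entire, decays rapidly on vertical lines, and has $\Omega(0)=1$. For $y>0$,
\begin{equation}\label{4.2}
 \frac1{2\pi i}\int_{(1)}y^{-z}\Omega(z)\frac{dz}z=\omega^+\Big(\frac{\log y}{\cL}\Big),
\end{equation}
and the same integral on the line $\operatorname{Re}z=-1$ is smaller by $1$.

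Let $s=1/2+it$ with $T\le t\le2T$, and let $q$ be the conductor of $\chi$. Put $\kappa=\cL^{-1}\log(qt/2\pi T)$, so that $\kappa\ll_q1/\cL$. By \eqref{4.2},
\begin{multline}\label{4.3}
 \sum_n\frac{b_\theta(n)\chi(n)}{n^s}\omega^+(u_n-\kappa)\\
 =\frac1{2\pi i}\int_{(1)}L(s+z,\chi)M_\theta(s+z,\chi)\Big(\frac{qt}{2\pi T}\Big)^z\Omega(z)\frac{dz}z .
\end{multline}
We move the line to $\operatorname{Re}z=-1$. The pole at $z=0$ gives $L(s,\chi)M_\theta(s,\chi)$. If $q=1$ there is also a pole at $z=1-s$, which gives $O_\theta(T^{-1})$ by the decay of $\Omega$.

On the new line we use the functional equation $L(s,\chi)=\Delta(s,\chi)L(1-s,\bar\chi)$. By Stirling's formula there is a number $\epsilon_\chi$ of modulus $1$ such that, for $z=-1+iy$,
\[
 \Delta(s+z,\chi)=\epsilon_\chi q^{-it}e^{i\vartheta(t)}\Big(\frac{qt}{2\pi}\Big)^{-z}+O_q(1+y^2).
\]
Indeed, the relative error is $O((1+y^2)/T)$ when $|y|\le T^{1/2}$, and otherwise both the left side and the main term are $O_q(y^2)$. On this line we also have
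\[
 L(1-s-z,\bar\chi)\ll1,\quad M_\theta(s+z,\chi)\ll T^{3\theta/2},\quad\Omega(z)\ll_\theta\frac{T^{-1/2}}{(1+|y|)^{4}}.
\]
So the error in Stirling's formula contributes $O_{q,\theta}(T^{-1/3})$. In the main term we expand both Dirichlet series, and we meet the integral \eqref{4.2} on $\operatorname{Re}z=-1$ with argument $Td/m$. Thus \eqref{4.3} becomes
\begin{multline}\label{4.4}
 L(s,\chi)M_\theta(s,\chi)=\sum_n\frac{b_\theta(n)\chi(n)}{n^s}\omega^+(u_n-\kappa)\\
 +\epsilon_\chi e^{i\vartheta(t)}D_\chi(t;w_j^*)+O_{q,\theta}(T^{-1/3}),
\end{multline}
where, for $v\ge0$,
\[
 w_j^*(u,v)=P(u/\theta)\big(1-\omega^+(1+u-v)\big).
\]
We also put $w_j(u,v)=P(u/\theta)\omega^-(u+v)$ for $v\ge0$, and we cut off both functions smoothly in $v<0$. On the support of $w_j^*$ we have $v\le1/2-3\theta+u$ and $u\le\theta$. Hence $u+v\le1/2-\theta$ on both supports, and both functions are admissible. Moreover
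\[
 \sum_n\frac{b_\theta(n)\chi(n)}{n^s}\omega^-(u_n)=1+U_\chi(t;w_j).
\]

Put $e_j(n)=b_{\theta}(n)(\omega^+(u_n)-\omega^-(u_n))$. Averaging \eqref{4.4} over $j$, we get
\begin{equation}\label{4.5}
 E_\chi(t)=\sum_n\frac{\chi(n)}{n^s}\cdot\frac1J\sum_{j=1}^Je_j(n)+\frac1J\sum_{j=1}^Jr_j(t)+O_{q,J}(T^{-1/3}),
\end{equation}
where, with the function $\omega^+$ belonging to $\theta_j$,
\[
 r_j(t)=-\int_0^{\kappa}\sum_n\frac{b_{\theta_j}(n)\chi(n)}{n^s}(\omega^+)'(u_n-x)\,dx .
\]
The mean value theorem for Dirichlet polynomials and Gallagher's lemma (see \cite[Chapter 9]{IK}) give, for any coefficients $a_n$ and any well-spaced $\Gamma$,
\begin{equation}\label{4.6}
 \sum_{t\in\Gamma}\Big|\sum_{n\le T}a_nn^{-it}\Big|^2\ll T\cL\sum_{n\le T}|a_n|^2 .
\end{equation}
In $r_j$ we take the absolute value inside the integral and extend the range to $|x|\ll_q1/\cL$, which does not depend on $t$. Minkowski's inequality, \eqref{4.6} and Lemma \ref{lem3} then give $\sum_{t\in\Gamma}|r_j(t)|^2\ll_{q,j}T/\cL$. So only the first term of \eqref{4.5} matters.

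The sequence $e_j$ is supported on $u_n\in I_j=[1/2-2\theta_j,1/2+4\theta_j]$, and $|e_j(n)|\le|b_{\theta_j}(n)|$. For $i\le j$ we apply Cauchy's inequality and Lemma \ref{lem3} on the shorter interval $I_j$. This gives
\[
 \sum_n\frac{|e_i(n)e_j(n)|}{n}\ll\Big(\frac{\theta_j}{\theta_i}\Big)^{1/2}=2^{i-j}.
\]
Therefore
\[
 \sum_n\frac1n\Big|\frac1J\sum_{j=1}^Je_j(n)\Big|^2\ll\frac1J,
\]
and \eqref{4.6} proves the first bound in \eqref{4.1}. Lemma \ref{lem2} for a $1\times1$ array gives $\sum_{t\in\Gamma}|G_\chi(t)|^4\ll_JT\cL$. Since $|\Gamma|\ll T\cL$ and $F_\chi=1+G_\chi+E_\chi$, the second bound follows.
\end{proof}

\section{Non-vanishing on intersections}\label{sec5}
We now prove Theorem \ref{thm3}. By Lemma \ref{lem4} we can choose $J$ and then $C$, both depending only on $\delta$, so that for large $T$ every character $\chi$ of the array satisfies
\[
 \sum_{t\in\Gamma}|E_\chi(t)|^2\le\frac{\delta}{16}T\cL,\qquad\sum_{t\in\Gamma}|F_\chi(t)|^2\le CT\cL .
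\]
Put $c(\delta)=\delta^2/(16C)$, and let $\cB$ be the set of pairs counted in the theorem.

Take $(a,b)\in\cB$, and write $S=\Gamma_a\cap\Gamma'_b$ and $\chi=\chi_{ab}$. Then $|S|\ge\delta T\cL$, and $F_\chi$ is non-zero at fewer than $c(\delta)T\cL$ points of $S$. By Cauchy's inequality,
\[
 \Big|\sum_{t\in S}F_\chi(t)\Big|\le\frac{|S|}4,\qquad\Big|\sum_{t\in S}E_\chi(t)\Big|\le\frac{|S|}4 .
\]
Since $G_\chi=F_\chi-1-E_\chi$, it follows that
\begin{equation}\label{5.1}
 -\operatorname{Re}\sum_{t\in S}G_\chi(t)\ge\frac{\delta}{2}T\cL .
\end{equation}

Let $\bG(t)$ be the matrix whose $(a,b)$ entry is $G_{\chi_{ab}}(t)$ if $(a,b)\in\cB$, and $0$ otherwise. Summing \eqref{5.1} over $\cB$, we obtain
\begin{align*}
 \frac\delta2T\cL|\cB|&\le\sum_{t\in\Gamma}\Big|\sum_{a,b}1_{\Gamma_a}(t)\,\bG_{ab}(t)\,1_{\Gamma_b'}(t)\Big|\\
 &\le(|A||B|)^{1/2}\sum_{t\in\Gamma}\|\bG(t)\|_4 .
\end{align*}
The matrix $\bG(t)$ is a combination of $2J$ matrices of the kind treated in Lemma \ref{lem2}. Here the factor $e^{i\vartheta(t)}$ is common to all entries, and the numbers $\epsilon_\chi$ are absorbed into the $s_{ab}$. By H\"older's inequality and that lemma,
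\[
 |\cB|\ll_\delta(|A||B|)^{1/2}\big(|\cB|(|A|+|B|)\big)^{1/4}.
\]
Hence $|\cB|^3\ll_\delta|A|^2|B|^2(|A|+|B|)$, which proves Theorem \ref{thm3}. \qed

\begin{corollary}\label{cor1}
Let $\mathcal A$ be a finite set of characters, and let $T$ be sufficiently large in terms of $\mathcal A$ and $\delta$. Let $\Gamma\subset[T,2T]$ be well-spaced with $|\Gamma|\ge\delta T\cL$. Then for all but $O_\delta(1)$ characters $\chi\in\mathcal A$ we have $L(1/2+it,\chi)\ne0$ for at least $c(\delta)T\cL$ points $t\in\Gamma$.
\end{corollary}

\begin{proof}
If there are at least $r^2$ exceptions, arrange $r^2$ of them in an $r\times r$ array, and take $\Gamma_a=\Gamma_b'=\Gamma$. Only finitely many arrays can arise in this way, so Theorem \ref{thm3} applies for large $T$. It gives $r^2\ll_\delta r^{5/3}$.
\end{proof}

\section{Completion of the proof}\label{sec6}
We use two classical results on $\zeta(s)$. Let $N(T)$ count its zeros with $0<\gamma\le T$, with multiplicity. The first result \cite{HB} is that $N_s(T,\zeta)\ge\frac13N(T)$ for large $T$. The second is Fujii's bound \cite{FujI} (see \cite[\S9.25]{Tit}), which gives
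\begin{equation}\label{6.1}
 \int_0^{T}\big(N(t+h)-N(t)\big)^2dt\ll T\qquad\text{for }h\asymp1/\log T .
\end{equation}

By the first result, one of $[T/4,T/2]$ and $[T/2,T]$ contains $\gg T\log T$ ordinates of simple zeros on the critical line. We rename this interval $[T,2T]$, which only affects the constants in the theorems. Cut it into cells of length $1/\cL$, and let $n_l$ be the number of zeros in the $l$-th cell. By \eqref{6.1} with $h=2/\cL$, we have $\sum_ln_l^2\ll T\cL$. By Cauchy's inequality, $\gg T\cL$ cells contain a simple zero on the critical line. We choose one such zero from each of these cells, and keep either the even-numbered or the odd-numbered cells. This gives a well-spaced set $\Gamma\subset[T,2T]$ such that
\[
 |\Gamma|\ge\delta_0T\cL,\qquad\zeta(\tfrac12+it)=0\ne\zeta'(\tfrac12+it)\quad(t\in\Gamma),
\]
where $\delta_0>0$ is absolute. Put $\delta_{r+1}=c(\delta_r)$ for $r\ge0$.

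We first prove Theorem \ref{thm1}. The $O(X^{1/2})$ cyclic quartic fields may be discarded. For a squarefree integer $m$ let $\chi_m$ be the character of $\mathbb Q(\sqrt m)$, with $\chi_1$ trivial. Distinct $m$ give distinct characters. Every biquadratic field has the form
\[
 K=\mathbb Q(\sqrt{m_1m_2},\sqrt{m_1m_3})
\]
with $m_1,m_2,m_3$ squarefree and pairwise coprime, of either sign. Then
\[
 \zeta_K(s)=\zeta(s)L(s,\chi_{m_1}\chi_{m_2})L(s,\chi_{m_1}\chi_{m_3})L(s,\chi_{m_2}\chi_{m_3}),
\]
and $|d_K|\ge(m_1m_2m_3)^2$ by the conductor-discriminant formula. By symmetry we may assume that $M_i\le|m_i|<2M_i$, where the $M_i$ are powers of $2$ with
\begin{equation}\label{6.2}
 M_1\le M_2\le M_3,\qquad M_1M_2M_3\le X^{1/2}.
\end{equation}

Fix the $M_i$ and $m_1$. Let $A$ and $B$ be the sets of all squarefree integers in the ranges of $m_2$ and $m_3$, and put
\[
 \Gamma(m)=\{t\in\Gamma:\ L(\tfrac12+it,\chi_{m_1}\chi_m)\ne0\}.
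\]
By Corollary \ref{cor1}, all but $O(1)$ values $m_2\in A$ have $|\Gamma(m_2)|\ge\delta_1T\cL$. For each such $m_2$ we apply the corollary to $\Gamma(m_2)$. It shows that all but $O(1)$ values $m_3\in B$ have
\[
 |\Gamma(m_2)\cap\Gamma(m_3)|\ge\delta_2T\cL .
\]
So far we have lost $O(M_2+M_3)$ pairs. We now apply Theorem \ref{thm3} to the Latin array $(\chi_{m_2}\chi_{m_3})$. After the loss of $O(M_2^{2/3}M_3)$ further pairs, the set $\Gamma(m_2)\cap\Gamma(m_3)$ contains at least $\delta_3T\cL$ points with $L(1/2+it,\chi_{m_2}\chi_{m_3})\ne0$. Each of these points gives a simple zero of $\zeta_K(s)$.

Only finitely many arrays occur for a given $X$, so all this holds once $T$ is large in terms of $X$. Summing over $m_1$ and over the ranges \eqref{6.2}, we find that the number of exceptional fields is
\[
 \ll\sum_{M_1,M_2,M_3}M_1M_2^{2/3}M_3\ll X^{1/2}\sum_{M_1\le M_2}M_2^{-1/3}\ll X^{1/2}.
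\]
This proves \eqref{1.1}. The finitely many fields with $|d_K|\le X$ for which \eqref{1.2} fails all violate \eqref{1.1} once $T$ is large enough. So there are $O(X^{1/2})$ of them, and Theorem \ref{thm1} is proved.

We turn to Theorem \ref{thm2}. List the factors of $Z(s)/\zeta(s)$, with the $L(s,\chi_i)$ first. We show by induction on $r$ that, for all but a proportion $O_r(n^{-1/3})$ of the tuples, the first $r$ factors are simultaneously non-zero at $1/2+it$ for at least $\delta_rT\cL$ points $t\in\Gamma$. This is clear for $r=0$.

If the next factor is $L(s,\chi_i)$, then the earlier factors do not depend on $\chi_i$. We fix the other characters and apply Corollary \ref{cor1}. If the next factor is $L(s,\chi_i\chi_j)$, we fix all characters except $\chi_i$ and $\chi_j$. Each earlier factor depends on at most one of these two. So the set on which the earlier factors are all non-zero has the form $\Gamma_{\chi_i}\cap\Gamma'_{\chi_j}$, and Theorem \ref{thm3} applies to the Latin array $(\chi_i\chi_j)$. In either case we lose a proportion $O_r(n^{-1/3})$ of the tuples. Taking $r=k(k+1)/2$ proves Theorem \ref{thm2}.

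\medskip
{\bf Remark.} For a field with Galois group $(\mathbb Z/2\mathbb Z)^3$, Theorem \ref{thm2} with $k=3$ handles every factor of $\zeta_K(s)$ except $L(s,\chi_1\chi_2\chi_3)$. To treat that factor in the same way one would need an eighth moment version of Lemma \ref{lem1}, for polynomials of the same length. We are unable to prove this.

\end{document}
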